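\documentclass[a4paper,11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\pri}{\mathbb{P}}
\newcommand{\hsd}{\mathcal{H}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The symmetric trinoid maximises the first Steklov eigenvalue\\ on the pair of pants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the first normalised Steklov eigenvalue on a surface of genus zero with three boundary components has a unique maximiser: the free boundary minimal trinoid with the symmetries of a triangular prism. No symmetry of the competing metrics is assumed. More generally, for every $n\geq3$ the symmetric $n$-noid is the unique maximiser among all surfaces conformal to a sphere with at most $n$ collinear slits.
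\end{abstract}

\section{Introduction}

The Steklov problem on a compact Riemannian surface $(\Sigma,g)$ asks for harmonic functions satisfying $\partial_\eta f=\sigma f$ along $\partial\Sigma$, where $\eta$ is the outward unit conormal. The product $\bar\sigma_1(\Sigma,g)$ of the lowest nonzero eigenvalue $\sigma_1$ with the length of $\partial\Sigma$ is scale invariant. In 1954, Weinstock \cite{Wei} proved that $\bar\sigma_1\leq2\pi$ on simply connected surfaces, with equality for the round disc. Fraser and Schoen \cite{FS11,FS16} discovered that the maximisers for other topological types are \emph{free boundary minimal surfaces} in Euclidean balls, that is, minimal surfaces meeting the boundary sphere at a right angle. They identified the critical catenoid and the critical M\"obius band as the maximisers on the annulus and on the M\"obius band.

In genus zero, a maximiser exists for any number of boundary components and is embedded in the unit ball $\B^3$ \cite{FS16,KKMS}. Its behaviour as this number tends to infinity is described in \cite{GL,KS}. However, no maximiser with three or more boundary components has been identified (see \cite[\S\,1]{CO} and \cite[\S\,1]{KKMS}). The arguments for the annulus and the M\"obius band use a circle of conformal automorphisms, which no surface of negative Euler characteristic has. The computations of Oudet, Kao and Osting \cite{OKO} and of Chen and Osting \cite{CO} suggest very symmetric answers. For the pair of pants, the candidate is a trinoid with prismatic symmetry and $\bar\sigma_1\approx12.01$.

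This trinoid belongs to a well-known family of surfaces consisting of two nearly parallel discs joined by $n$ ribbons at their rim. Folha, Pacard and Zolotareva \cite{FPZ} obtained such surfaces for large $n$ by gluing. Equivariant min-max constructions are due to Ketover \cite{Ket} and to Franz and Schulz \cite{FrSc}, and Schulz \cite{Sch} used the cases of one and two ribbons to find minimal discs and annuli in ellipsoids. Karpukhin, Kusner, McGrath and Stern \cite{KKMS} maximised $\bar\sigma_1$ among metrics with a prescribed symmetry group. All these approaches impose the symmetry from the start. We prove that on the pair of pants the symmetry is forced by maximality.

\textbf{Notation.}
We identify $\R^3$ with $\C\times\R$ and write $\hsd^2$ for area. For $n\geq3$, the prismatic group $\pri_n$ is generated by
\[
(X,w)\mapsto(e^{2\pi i/n}X,w),\qquad (X,w)\mapsto(\overline X,w),\qquad (X,w)\mapsto(X,-w).
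\]
All surfaces below are compact, connected and orientable with nonempty boundary, and all metrics are smooth. Two surfaces are \emph{$\sigma$-homothetic} if there is a conformal diffeomorphism between them whose conformal factor is constant on the boundary. Such surfaces have the same $\bar\sigma_1$. We call a surface of genus zero \emph{collinear} if it has an anticonformal involution $\iota$ mapping each boundary component to itself. We do not require $\iota$ to be an isometry. Equivalently, the interior is conformal to the Riemann sphere slit along disjoint segments of one line. Every pair of pants is collinear, because its hyperbolic metric with geodesic boundary is the double of a right-angled hexagon along three sides.

Surfaces as in the following statement are known to exist \cite{KKMS}. We give a short construction in order to have all the properties we need at hand.

\begin{proposition}\label{prop:model}
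For every $n\geq3$ there is an embedded, $\pri_n$-invariant free boundary minimal surface $\Xi_n\subset\B^3$ with the following properties.
\begin{enumerate}[label={\normalfont(\roman*)},nosep]
\item $\Xi_n$ has genus zero and $n$ boundary components.
\item The reflection in the horizontal plane preserves each boundary component.
\item $\sigma_1(\Xi_n)=1$, and hence $\bar\sigma_1(\Xi_n)=2\hsd^2(\Xi_n)$.
\end{enumerate}
\end{proposition}

\begin{theorem}\label{thm:pants}
Let $\Sigma$ have genus zero and three boundary components. Every metric $g$ on $\Sigma$ satisfies
\[
\bar\sigma_1(\Sigma,g)\leq2\hsd^2(\Xi_3),
\]
with equality if and only if $(\Sigma,g)$ is $\sigma$-homothetic to $\Xi_3$.
\end{theorem}

This is the case $n=3$ of the following result.

\begin{theorem}\label{thm:main}
Let $n\geq3$. Every collinear surface $(\Sigma,g)$ with at most $n$ boundary components satisfies $\bar\sigma_1(\Sigma,g)\leq2\hsd^2(\Xi_n)$, with equality if and only if $(\Sigma,g)$ is $\sigma$-homothetic to $\Xi_n$.
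\end{theorem}

Chodosh and Gianocca \cite{CG} recently proved that every embedded free boundary minimal surface of genus zero in $\B^3$ has $\sigma_1=1$. The case of annuli was obtained independently by Parise and Zhu \cite{PZ}. We use this fact only to derive the following consequence.

\begin{corollary}\label{cor:area}
Every embedded free boundary minimal surface in $\B^3$ with genus zero and three boundary components has area at most $\hsd^2(\Xi_3)$. Equality holds only for surfaces congruent to $\Xi_3$.
\end{corollary}

Our proof turns $\Xi_n$ into test functions on every collinear surface, whatever its conformal type. Replacing the two horizontal coordinates by their harmonic conjugates converts the upper half of $\Xi_n$ into a spacelike graph over a convex planar domain, as in Calabi's correspondence \cite{Cal}. The height of this graph vanishes at $n$ equally spaced boundary points (section~\ref{sec:model}). By Dubinin's dissymmetrisation \cite{Dub}, these points can be moved to arbitrary positions without changing the Lorentzian area of the graph or the relevant boundary integrals. The Lorentzian area then bounds a difference of two Dirichlet energies from below, in any conformal structure. We estimate one energy by the Rayleigh principle and the other by its dual form for conjugate functions, which goes back to Hersch, Payne and Schiffer \cite{HPS}. This proves Theorem~\ref{thm:main} when $\iota$ preserves boundary length (section~\ref{sec:estimate}).

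The general case does not follow by averaging, since $\sigma_1$ is not a concave function of the boundary measure. In section~\ref{sec:control} we use a fixed point argument to produce test maps which are almost sphere-valued on the boundary. We then show that asymmetry is never profitable. The reason is that the height function carries less than one third of the energy of $\Xi_n$.

\begin{remark}
We do not obtain a closed formula for $\hsd^2(\Xi_3)$, nor do we exclude other free boundary minimal pairs of pants with smaller area. For $n\geq4$, collinearity is a true restriction, and the computations in \cite{OKO,CO} find larger eigenvalues without it.
\end{remark}

\section{Model construction}\label{sec:model}

Let $\Sigma$ be collinear with $k$ boundary components. By Koebe's theorem we may regard $\Sigma$ as a circle domain and $\iota$ as the reflection in a circle orthogonal to all boundary circles. The fixed set of $\iota$ thus consists of $k$ arcs, the \emph{seams}, which cut $\Sigma$ into two closed discs $H$ and $\iota H$. The words \emph{even} and \emph{odd} refer to $\iota$ unless stated otherwise. For scalar or vector-valued $f\in H^1(\Sigma)$ let
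\[
D(f)=\frac12\int_\Sigma\abs{\nabla f}^2,
\]
and let $D(\cdot,\cdot)$ be the associated bilinear form. If $f$ is even or odd, then $D(f)=\int_H\abs{\nabla f}^2$.

A \emph{weight} is a measure $\mu$ on $\partial\Sigma$ with smooth positive density, and $\abs\mu$ is its mass. An eigenfunction of $\mu$ with eigenvalue $\sigma$ is a nonzero $f$ such that $D(f,\psi)=\sigma\int f\psi\,d\mu$ for all $\psi$. Eigenfunctions are smooth and, by unique continuation, do not vanish on any arc of $\partial\Sigma$. We call $\mu$ \emph{admissible} if its lowest nonzero eigenvalue is at least $1$, that is, if
\begin{equation}\label{eq:adm}
I_\mu(f):=D(f)-\int\abs f^2\,d\mu+\frac1{\abs\mu}\abs[\Big]{\int f\,d\mu}^2\geq0\qquad\text{for all }f.
\end{equation}
In that case, any nonzero $f$ with $\int f\,d\mu=0=I_\mu(f)$ is an eigenfunction with eigenvalue $1$. For every metric $g$, the boundary length measure multiplied by $\frac12\sigma_1$ is admissible and has mass $\frac12\bar\sigma_1(\Sigma,g)$.

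\begin{lemma}\label{lem:nodal}
Let $f$ be an even eigenfunction for the lowest nonzero eigenvalue of a weight. Then there are no four points in cyclic order on $\partial H$ at which $f$ is alternately positive and negative.
\end{lemma}

\begin{proof}
By Courant's theorem, $\{f>0\}$ and $\{f<0\}$ are connected. So are their images under the folding map $\Sigma\to H$. Two disjoint paths in a disc cannot join interlacing pairs of boundary points.
\end{proof}

We fix $n\geq3$. For $0<\tau<\pi/n$ let $\Sigma_\tau$ be the bordered Riemann surface obtained by doubling the closed unit disc $H$ along the $n$ seams $\{e^{i\theta}:\abs{\theta-2\pi j/n}\leq\tau\}$. The group $\pri_n$ acts on $\Sigma_\tau$ with fundamental domain $S=\{z\in H:0\leq\arg z\leq\pi/n\}$, and the horizontal reflection acts as $\iota$. Let $e(\tau)$ be the infimum of $D(v)$ over all equivariant maps $v=(X,w)\in H^1(\Sigma_\tau;\C\times\R)$ with $\abs v=1$ on $\partial\Sigma_\tau$. We call such a map \emph{normalised} if, on $S$, we have $w\geq0$ and $X$ takes values in the closed wedge $\{0\leq\arg\leq\pi/n\}$.

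\begin{lemma}\label{lem:minimiser}
The infimum $e(\tau)$ is attained by exactly one normalised map $v$. This map is smooth, and there is an admissible, $\pri_n$-invariant weight $\mu$ such that $D(v,\psi)=\int v\cdot\psi\,d\mu$ for all $\psi$.
\end{lemma}

\begin{proof}
The even extension of $(z,0)$ is a competitor, and the direct method gives a minimiser $(X,w)$. Let $\phi$ be the $\pi$-periodic function which interpolates linearly between $\phi(0)=0$, $\phi(\pi/n)=\pi/n$ and $\phi(\pi)=0$. The map $F(re^{i\theta})=re^{i\phi(\theta)}$ is $1$-Lipschitz, preserves norms, and maps each of the lines $\R$ and $e^{i\pi/n}\R$ into itself. Hence $(F\circ X,\abs w)$ extends equivariantly from $S$ to a normalised minimiser.

Let $v=(X,w)$ be any normalised minimiser. Averaging variations over $\pri_n$ shows that $v$ is weakly harmonic with free boundary on the unit sphere. It is therefore smooth \cite{Sche,LP}, and $\partial_\eta v$ is parallel to $v$. As $v$ is nonconstant, the Hopf lemma for $\abs v^2$ gives $v\cdot\partial_\eta v>0$. This defines $\mu$, and $\abs\mu=D(v)$. At the endpoints of the seams, $w=0$ and $\abs X=1$. By equivariance, the image of $X$ spans $\C$ over $\R$.

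We claim that
\begin{equation}\label{eq:odd}
D(f)\geq\int f^2\,d\mu\quad\text{if $f$ is odd under a plane reflection in }\pri_n.
\end{equation}
For a vertical mirror, the component of $X$ normal to the mirror is an eigenfunction with one sign on each side. It is thus a first eigenfunction of the mixed problem on one side. This gives \eqref{eq:odd}, with equality only for multiples of that component. The same argument applies to the horizontal mirror if $w\not\equiv0$. If $w\equiv0$, let $f$ be the lowest $\iota$-odd eigenfunction. It is simple and has one sign on $H$, so $(\sqrt{1-t^2f^2}X,tf)$ is a competitor for small $t$. Its energy is $e(\tau)+t^2(D(f)-\int f^2d\mu)+O(t^4)$, and \eqref{eq:odd} follows again.

Suppose that the lowest nonzero eigenvalue of $\mu$ is less than $1$. By \eqref{eq:odd}, a corresponding eigenfunction is $\pri_n$-invariant. It changes sign on the boundary, so its rotational symmetry contradicts Lemma~\ref{lem:nodal}. Thus $\mu$ is admissible.

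Let $(\tilde X,\tilde w)$ be another normalised minimiser. Averaging \eqref{eq:odd} over the $n$ vertical mirrors gives $D(\tilde X)\geq\int\abs{\tilde X}^2d\mu$. Also $D(\tilde w)\geq\int\tilde w^2d\mu$. The sum of these inequalities reads $e(\tau)\geq\abs\mu$, so both are equalities. Hence $\tilde X=\alpha X$ with $\alpha\geq0$, and evaluation at the end of a seam gives $\alpha=1$. Then $\tilde w=w$ on the boundary, and therefore everywhere.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
The function $e$ is positive. It is continuous, since the discs for nearby values of $\tau$ are related by equivariant maps with bi-Lipschitz constant close to $1$. We claim that $e$ tends to $0$ at both ends of its domain. Near a point $\zeta\in\partial H$, let $\psi$ be a logarithmic cutoff function of small energy which equals $1$ close to $\zeta$. For $\tau$ close to $\pi/n$, use the competitor which equals $(\psi\zeta,0)$ near the midpoint $\zeta$ of each arc between seams and vanishes elsewhere. For $\tau$ close to $0$, use $(\zeta\sin\frac{\pi\psi}2,\cos\frac{\pi\psi}2)$ near the midpoint $\zeta$ of each seam and $(0,1)$ elsewhere on $H$. This proves the claim. We fix $\tau$ at which $e$ is maximal and take $v,\mu$ from Lemma~\ref{lem:minimiser}.

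Let $g$ be an invariant conformal metric on $\Sigma_\tau$, let $Q$ be the trace-free part of $dv\cdot dv$, and set $g_t=g-tQ$ for small $t>0$. Map $(S,g_t)$ conformally onto $S$, fixing $0$, $1$ and $e^{i\pi/n}$, and extend by reflection. This identifies $(\Sigma_\tau,g_t)$ equivariantly with some $\Sigma_{\tau'}$. The normalised minimiser $v_t$ for $g_t$ therefore satisfies
\[
e(\tau)\geq D_{g_t}(v_t)=D(v_t)+\frac t2\int\langle Q,dv_t\cdot dv_t\rangle+O(t^2),\qquad D(v_t)\geq e(\tau).
\]
In particular $D(v_t)\to e(\tau)$, so $v_t\to v$ strongly in $H^1$ by uniqueness. Dividing by $t$ and letting $t\to0$ yields $\int\abs Q^2\leq0$. Thus $v$ is weakly conformal.

If $w\equiv0$, then $dX=0$ along the seams, where the normal derivative of $X$ vanishes. The harmonic map $X$ would then be constant. So $w\not\equiv0$. By conformality, $2\mu$ is the length measure induced by $v$. Hence $v$ is a branched free boundary minimal immersion by first Steklov eigenfunctions, with area $D(v)=\abs\mu$. On a surface of genus zero with at least two boundary components, any such map is an embedding \cite[Proposition~8.1]{FS16}. We let $\Xi_n$ be its image.
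\end{proof}

From now on, $H_0$ denotes the upper half of $\Xi_n$ and $(X_0,w_0)$ denotes the position vector. We set
\begin{equation}\label{eq:constants}
a=D(X_0),\qquad c=D(w_0),\qquad A=a+c=\hsd^2(\Xi_n),\qquad\lambda=A/n.
\end{equation}
The boundary of $H_0$ consists of $n$ seams and $n$ spherical arcs of length $\lambda$. Let $s_0\colon\partial H_0\to\R/A\Z$ increase as arclength along the spherical arcs, be constant on each seam, and vanish on the seam through $z=1$. Write $w_0=\omega\circ s_0$ on $\partial H_0$. The function $\omega\geq0$ is $1$-Lipschitz and satisfies $\omega(-s)=\omega(s)=\omega(s+\lambda)$. By the Hopf lemma it vanishes only on $\lambda\Z$. It is real analytic elsewhere, because free boundaries on an analytic support surface are analytic \cite{Lew}. The eigenvalue equation gives $\int_0^A\omega^2\,ds=c$.

\begin{lemma}[Conjugate graph]\label{lem:conjugate}
There are a compact convex domain $P\subset\C$, a piecewise smooth, injective parametrisation $\Gamma\colon\R/A\Z\to\partial P$ and a $1$-Lipschitz function $W\colon\C\to[0,1]$ with the following properties.
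\begin{enumerate}[label={\normalfont(\roman*)},nosep]
\item $\Gamma(s+\lambda)=e^{2\pi i/n}\Gamma(s)$, $\Gamma(-s)=\overline{\Gamma(s)}$ and $\Gamma(0)>0$. The function $W$ is invariant under the same rotation and reflection.
\item $W\circ\Gamma=\omega$ and $\abs{\Gamma'}^2+\omega^2=1$.
\item The harmonic extension $y_0$ of $\Gamma\circ s_0$ is a conformal diffeomorphism from the interior of $H_0$ onto the interior of $P$ with the metric $g_P=g_{\mathrm{Eucl}}-dW^2$.
\item $2\int_P\sqrt{1-\abs{\nabla W}^2}=a-c>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $y_0$ on $H_0$ by $dy_0=i\,{\star}dX_0$ and $y_0=0$ at the centre $z=0$. Its tangential derivative along $\partial H_0$ is $i\partial_\eta X_0$, which is $0$ on the seams and $iX_0$ on the spherical arcs. Thus $y_0=\Gamma\circ s_0$ on $\partial H_0$, with $\Gamma'=iX_0$. The map $y_0$ commutes with the rotation and the reflection in (i).

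For each unit vector $\xi\in\C$, the function $X_0\cdot\xi$ is an even first eigenfunction. It vanishes on no boundary arc. By Lemma~\ref{lem:nodal}, $\Gamma\cdot i\xi$ is strictly increasing on one arc of $\R/A\Z$ and strictly decreasing on the complementary arc. So $\Gamma$ meets each line for at most two parameters. It is therefore a simple curve bounding a convex domain $P$. By symmetry, $0$ is an interior point of $P$ and $\Gamma$ is positively oriented. Replacing $y_0$ with $-y_0$ if necessary, we have $\Gamma(0)>0$.

The Rad\'o--Kneser--Choquet theorem \cite[Chapter~3]{Dur} states that a harmonic map of a disc whose continuous boundary values run once and weakly monotonically around a convex curve is a diffeomorphism in the interior. So we may define $W=w_0\circ y_0^{-1}$ inside $P$. Writing $g$ for the induced metric of $\Xi_n$, we have
\[
dy_0\cdot dy_0-dw_0^2=\abs{\nabla X_0}^2g-dX_0\cdot dX_0-dw_0^2=(1-\abs{\nabla w_0}^2)\,g.
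\]
The last factor is nonnegative. It cannot vanish where $dy_0$ has rank two. This proves (iii) and $\abs{\nabla W}<1$. Twice the area of $g_P$ equals $\int_{H_0}(\abs{\nabla y_0}^2-\abs{\nabla w_0}^2)=a-c$, which is (iv). As $P$ is convex, $W$ is $1$-Lipschitz. We extend it to $\C$ by composing with the nearest point projection onto $P$.
\end{proof}

\section{Energy estimate}\label{sec:estimate}

The next lemma is the version of Dubinin's dissymmetrisation \cite{Dub} that we need.

\begin{lemma}[Dissymmetrisation]\label{lem:dis}
Let $F\subset\R/A\Z$ have at most $n$ elements. There is a continuous, piecewise linear function $\ell\colon\R/A\Z\to[0,\lambda/2]$ with slopes $\pm1$ which vanishes on $F$ and takes all but finitely many values in $[0,\lambda/2]$ exactly $2n$ times.
\end{lemma}

\begin{proof}
We prove the following by induction on $n\geq1$. On any $n$ compact, possibly degenerate intervals of total length $2nh$, there is a function with slopes $\pm1$ and values in $[0,h]$ which vanishes at all endpoints and takes all but finitely many values $2n$ times in total. The lemma follows by enlarging $F$ to $n$ points and cutting the circle there.

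For $n=1$, take the distance to the endpoints. For $n>1$, let $2t\leq2h$ be the smallest length. On the two end pieces of length $t$ of each interval, let $\ell$ be the distance to the endpoint. There remain $n-1$ intervals of total length $2n(h-t)$. From one end of the longest, cut off a piece of length $2(h-t)$, and on it let $\ell-t$ be the distance to its endpoints. What is left are $n-1$ intervals of total length $2(n-1)(h-t)$, on which the induction hypothesis defines $\ell-t$.
\end{proof}

Given such a function $\ell$, we rearrange the conjugate graph. Write $\Gamma(s)=\abs{\Gamma(s)}e^{i\varphi(s)}$, where $\varphi$ increases strictly from $0$ to $\pi/n$ on $[0,\lambda/2]$. Set
\[
\tilde\varphi(s)=\int_0^s\varphi'(\ell(t))\,dt,\qquad\tilde\Gamma(s)=\abs{\Gamma(\ell(s))}e^{i\tilde\varphi(s)},\qquad\tilde\omega=\omega\circ\ell.
\]
Then $\tilde\varphi(A)=2\pi$, so $\tilde\Gamma$ is a piecewise smooth Jordan curve bounding a star-shaped domain $\tilde P$. The map $\Pi(re^{i\tilde\varphi(s)})=re^{i\varphi(\ell(s))}$ is continuous on $\C$ and is a rotation or a reflection on each of finitely many sectors. Hence $\tilde W=W\circ\Pi$ is $1$-Lipschitz. Moreover, $\Pi\circ\tilde\Gamma=\Gamma\circ\ell$, and $\Pi$ maps $\tilde P$ onto a fundamental sector of $P$, covering almost every point $2n$ times. Therefore
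\begin{equation}\label{eq:dis}
\begin{gathered}
\tilde W\circ\tilde\Gamma=\tilde\omega,\qquad\abs{\tilde\Gamma'}^2+\tilde\omega^2=1,\\
\int_0^A\abs{\tilde\Gamma'}^2=a,\qquad\int_0^A\tilde\omega^2=c,\qquad2\int_{\tilde P}\sqrt{1-\abs{\nabla\tilde W}^2}=a-c.
\end{gathered}
\end{equation}
The function $\tilde\omega$ is $1$-Lipschitz and vanishes on $F$.

We now transplant these data to a collinear surface $\Sigma$. Let $\nu$ be an even, nonnegative measure on $\partial\Sigma$ with bounded density and mass $A$. Let $s\colon\partial H\to\R/A\Z$ be the continuous map which satisfies $ds=2\,d\nu$ on $H\cap\partial\Sigma$, is constant on each seam, and vanishes on one chosen seam. We define the following objects.
\begin{itemize}[nosep]
\item $y\colon H\to\C$ is the harmonic extension of $\tilde\Gamma\circ s$, and $w=\tilde W\circ y$.
\item $\gamma$ is the even extension of $-i\tilde\Gamma'\circ s$ to $\partial\Sigma$, and $\zeta$ is the odd extension of $\tilde\omega\circ s$.
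\item $X$ is the even function with $dy=i\,{\star}dX$ on $H$. It is unique up to a constant.
\end{itemize}
The boundary values of $y$ are Lipschitz, so these functions have finite energy. By \eqref{eq:dis} and the Cauchy--Riemann equations,
\begin{equation}\label{eq:data}
\abs\gamma^2+\zeta^2=1\ \ \nu\text{-a.e.},\qquad\int\abs\gamma^2d\nu=a,\qquad\int\zeta^2d\nu=c,\qquad D(X,\psi)=\int\gamma\cdot\psi\,d\nu
\end{equation}
for all $\psi\in H^1(\Sigma;\C)$.

\begin{lemma}[Energy estimate]\label{lem:key}
We have $D(X)-\int_H\abs{\nabla w}^2\geq a-c$. If equality holds, then $dy\cdot dy-dw^2$ is almost everywhere a multiple of the metric on $H$.
\end{lemma}

\begin{proof}
The quadratic form $dy\cdot dy-dw^2$ is nonnegative, because $\tilde W$ is $1$-Lipschitz. At almost every point where the Jacobian $Jy$ is nonzero, its determinant is $(1-\abs{\nabla\tilde W}^2\circ y)(Jy)^2$. Comparing trace and determinant gives
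\[
\abs{\nabla y}^2-\abs{\nabla w}^2\geq2\sqrt{1-\abs{\nabla\tilde W}^2\circ y}\;\abs{Jy},
\]
where the right-hand side is read as $0$ if $Jy=0$. Equality holds only where the form is a multiple of the metric. Since $y|_{\partial H}$ winds once around $\partial\tilde P$, the image of $y$ contains $\tilde P$. We integrate and use the area formula, \eqref{eq:dis} and $\abs{\nabla y}=\abs{\nabla X}$.
\end{proof}

\begin{proposition}[Even weights]\label{prop:even}
Let $\Sigma$ be collinear with at most $n$ boundary components, and let $\mu$ be an even admissible weight. Then $\abs\mu\leq A$. If equality holds, there is a conformal diffeomorphism $\Sigma\to\Xi_n$ carrying $2\mu$ to the length measure of $\partial\Xi_n$.
\end{proposition}

\begin{proof}
Assume that $t:=A/\abs\mu\leq1$. We apply the construction above with $\nu=t\mu$, taking for $F$ the set of values of $s$ on the seams. Normalise $X$ by $\int X\,d\mu=0$. Then \eqref{eq:data} and \eqref{eq:adm} give
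\[
D(X)^2=\Bigl(\int\gamma\cdot X\,d\nu\Bigr)^2\leq at\int\abs X^2d\mu\leq at\,D(X).
\]
The function $w$ vanishes on the seams. Its odd extension has mean zero, so $D(w)\geq\int w^2d\mu=c/t$. By Lemma~\ref{lem:key},
\[
a-c\leq D(X)-D(w)\leq ta-c/t.
\]
Hence $t=1$, which proves the inequality, and all the estimates above are equalities.

In particular, $w$ is an eigenfunction of $\mu$. So $\omega\circ\ell$ is smooth on the complement of $F$, and it is positive there by the Hopf lemma. Suppose that $\ell$ has a corner with value $l\in(0,\lambda/2)$. Smoothness of $\omega\circ\ell$ forces all odd derivatives of $\omega$ to vanish at $l$. By analyticity, $\omega(2l)=\omega(0)=0$, which is false. Therefore $\ell$ turns only at the values $0$ and $\lambda/2$. This means that $\ell$ is the distance to $F=\lambda\Z/A\Z$, and so $\tilde\Gamma=\Gamma$ and $\tilde W=W$.

By the Rad\'o--Kneser--Choquet theorem and the equality case of Lemma~\ref{lem:key}, $y$ maps the interior of $H$ conformally onto that of $(P,g_P)$. The conformal map $\Phi=y_0^{-1}\circ y$ extends to a homeomorphism $H\to H_0$, and $s_0\circ\Phi=s$ because $\Gamma$ is injective. Thus $\Phi$ maps seams onto seams and $2\mu$ to length. We extend it to $\Sigma$ by reflection.
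\end{proof}

For weights which are not even we need quantitative information on $\Xi_n$. We set
\[
\kappa=\frac cA,\qquad\Theta(B)=1-2\kappa-2B-\frac\kappa{1-B}.
\]
The function $\Theta$ is decreasing on $[0,1)$. We also recall Weinstock's test map \cite{Wei}. Given a measure on $\partial\Sigma$ with bounded positive density, one can choose a conformal map $z$ from $H$ onto the unit disc whose even extension has mean zero. This extension satisfies $D(z)=2\pi$, and $\abs z=1$ on $\partial\Sigma$.

\begin{lemma}\label{lem:numbers}
There is $B\in(0,\frac15]$ such that $2\pi/A\leq1+B$ and $\Theta(B)>0$.
\end{lemma}

\begin{proof}
Weinstock's test map on $\Xi_n$ gives $A\leq2\pi$. The critical catenoid has $\sigma_1=1$ and area $2\pi/t_0$, where $t_0\tanh t_0=1$ \cite{FS11}. Here $t_0<6/5$, since $e^{12/5}>11$. Proposition~\ref{prop:even} applies to it, with $\iota$ the reflection in a plane through its axis. Thus
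\[
1\leq2\pi/A<6/5.
\]
The inequality $\Theta(B)>0$ is equivalent to $\kappa<(1-2B)(1-B)/(3-2B)$. In particular, it follows from
\begin{equation}\label{eq:suff}
\kappa<\tfrac13-\tfrac79B.
\end{equation}
Each spherical arc of $\partial H_0$ has length $\lambda\leq2\pi/n$ and ends on the equator. Hence $\omega(s)\leq\sin s$ on $[0,\lambda/2]$, and
\begin{equation}\label{eq:kappa}
\kappa=\frac2\lambda\int_0^{\lambda/2}\omega^2\leq\frac12-\frac{\sin\lambda}{2\lambda}.
\end{equation}
If $n\geq4$, then $\kappa\leq\frac12-\frac1\pi<0.182<\frac{12}{65}$, which means that $\Theta(\frac15)>0$. If $n=3$ and $2\pi/A\leq\frac{21}{20}$, then \eqref{eq:kappa} gives $\kappa\leq\frac12-\frac{3\sqrt3}{8\pi}<0.294<\frac{53}{180}$, so \eqref{eq:suff} holds with $B=\frac1{20}$.

It remains to treat $n=3$ and $B:=2\pi/A-1\in[\frac1{20},\frac15]$. Here $\lambda=2\pi/(3+3B)$. Let $p$ be the distance between the ends of a spherical arc, and let $q$ be the distance between the ends of a seam. An arc followed by a seam joins two points of the equator at distance $\sqrt3$ and passes through a third point of the equator. The law of cosines yields $p^2+pq+q^2\geq3$.

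The conormal of $H_0$ along the seams is vertical, and $w_0$ has zero total flux through $\partial H_0$. So each seam has length $\int_0^\lambda\omega$, and
\[
q\leq2-2\cos(\lambda/2)\leq1.
\]
The convex region $\{p^2+pq+q^2\leq3\}$ contains $(p,q)=(\sqrt3,0)$ and $(1,1)$. It follows that $p\geq1+(\sqrt3-1)(1-q)$, and thus $p^2\geq1+1.46(1-q)$. On the other hand, the horizontal projection of a spherical arc has speed $\sqrt{1-\omega'^2}$. By the inequalities of Cauchy--Schwarz and Wirtinger,
\[
p^2\leq\lambda\int_0^\lambda(1-\omega'^2)\leq\lambda^2-\pi^2\kappa.
\]
Together, these estimates give
\[
\pi^2\kappa\leq\lambda^2+0.46-2.92\cos(\lambda/2).
\]
The right-hand side is increasing and convex in $\lambda\in(0,\pi)$, and hence convex in $B$. It is less than $2.86$ at $B=\frac1{20}$ and less than $1.63$ at $B=\frac15$. The affine function $\pi^2(\frac13-\frac79B)$ exceeds $2.90$ and $1.75$ at these two points. This proves \eqref{eq:suff}.
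\end{proof}

\section{Control of the asymmetry}\label{sec:control}

In this section we prove Theorems~\ref{thm:pants} and \ref{thm:main} and Corollary~\ref{cor:area}. Let $\Sigma$ be collinear with $k\leq n$ boundary components, and let $\mu$ be any weight, with mass $M$. We fix $B$ as in Lemma~\ref{lem:numbers} and write $[x]$ for the point of $[-\sqrt B,\sqrt B]$ nearest to $x\in\R$. For an odd function $u\in H^1(\Sigma)$ with $\abs u\leq1$ and a number $b$ with $b^2\leq B$, we define the positive function
\begin{equation}\label{eq:chi}
\chi=\sqrt{1-b^2u^2}+bu.
\end{equation}
Multiplication by $\chi$ shifts a test function towards one half of $\Sigma$, at the following cost.

\begin{lemma}\label{lem:chi}
If $V\in H^1(\Sigma;\R^N)$ satisfies $\abs V\leq1$ and each of its components is even or odd, then
\[
D(\chi V)\leq D(V)+\frac{b^2}{1-b^2}D(u).
\]
\end{lemma}

\begin{proof}
The function $\vartheta=\arcsin(bu)$ is odd, and $\chi=\cos\vartheta+\sin\vartheta$. Hence
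\[
\abs{\nabla(\chi V)}^2=(1+\sin2\vartheta)\abs{\nabla V}^2+\tfrac12\langle\nabla\sin2\vartheta,\nabla\abs V^2\rangle+(1-\sin2\vartheta)\abs V^2\abs{\nabla\vartheta}^2.
\]
In an $\iota$-invariant conformal metric, the three terms containing $\sin2\vartheta$ are odd and integrate to zero. Finally, $\abs{\nabla\vartheta}^2\leq b^2\abs{\nabla u}^2/(1-b^2)$.
\end{proof}

The functions from section~\ref{sec:estimate} come with no useful pointwise bounds. We obtain such bounds by choosing the auxiliary measure $\nu$ through a fixed point argument.

\begin{proposition}[Almost spherical test maps]\label{prop:test}
For every $\varepsilon>0$ there are $b\in[-\sqrt B,\sqrt B]$ and a map $V=(Z,u)\in H^1(\Sigma;\C^N\times\R)$, for some $N$, with $Z$ even and $u$ odd, such that the following hold with $\chi$ as in \eqref{eq:chi}.
\begin{enumerate}[label={\normalfont(\roman*)},nosep]
\item $D(Z)\leq a+\varepsilon$ and $D(u)\leq c+\varepsilon$.
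\item $\abs V\leq1$ on $\Sigma$ and $\int(1-\abs V^2)\,d\mu\leq\varepsilon$.
\item $\int\chi Z\,d\mu=0$ and $b=\bigl[\frac1M\int\chi u\,d\mu\bigr]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $0<\delta<\min\{\frac14,\kappa\}$ and let $K$ be large. Fix an $\iota$-invariant conformal metric with boundary length measure $dl$. The set
\[
\mathcal K=\Bigl\{\rho\in L^2(\partial\Sigma):\rho\text{ is even},\ 0\leq\rho\leq K,\ \int\rho\,dl=A\Bigr\}
\]
is nonempty, closed and convex. Each $\rho\in\mathcal K$ defines a measure $\nu=\rho\,dl$ and a map $s$ as in section~\ref{sec:estimate}. The values of $s$ on the seams form a point of the torus $(\R/A\Z)^k$ which depends continuously on $\rho$. Choose points $F_1,\dots,F_N$ of this torus and a continuous partition of unity $\theta_1,\dots,\theta_N$ such that $\theta_j$ is supported where each coordinate is within $\delta$ of that of $F_j$. We regard $\theta_j$ as a function of $\rho$. For each $j$ we fix a dissymmetrisation for the set of coordinates of $F_j$.

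\emph{Step 1: a map associated with $\rho$.}
The construction preceding Lemma~\ref{lem:key} gives $\gamma_j,\zeta_j,w_j$ and $X_j$, where we normalise $\int X_j\,dl=0$. Let $U_j$ be the odd function with $D(U_j,\psi)=\int\zeta_j\psi\,d\nu$ for all $\psi$.

The Neumann data $\gamma_j\rho$ and $\zeta_j\rho$ are bounded by $K$ and depend continuously on $\rho$ in $L^2$. Indeed, $s$ varies continuously in the uniform norm, and $\tilde\Gamma'$ has finitely many discontinuities, whose preimage under $s$ is $\nu$-null. The solution operator of the Neumann problem is bounded from $L^2(\partial\Sigma)$ to $H^{3/2}(\Sigma)$. Thus $X_j$ and $U_j$ are bounded, continuous functions of $\rho$ with values in $H^1\cap C^{0,1/2}$.

Suppose that $\theta_j>0$. Then $w_j\leq\delta$ on the seams, so $(w_j-\delta)_+$ extends to an odd function $f\in H^1(\Sigma)$. By Lemma~\ref{lem:key} and \eqref{eq:data},
\[
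D(X_j)\geq a-c+D(f),\qquad\sqrt{D(U_j)D(f)}\geq\int\zeta_jf\,d\nu\geq c-\delta A>0.
\]
In particular, $D(X_j)$ and $D(U_j)$ are bounded away from zero on $\{\theta_j>0\}$. Writing $a=(a-c)+c$, the Cauchy--Schwarz inequality gives $\sqrt{aD(X_j)}\geq a-c+\sqrt{cD(f)}$. Consequently,
\begin{equation}\label{eq:pairing}
\sqrt{aD(X_j)}+\sqrt{cD(U_j)}\geq a-c+2\sqrt{c(c-\delta A)}\geq(1-2\delta)A.
\end{equation}
We define maps into $\C^N$ and $\R^N$ by
\[
Y=\Bigl(\sqrt{\theta_ja/D(X_j)}\;X_j\Bigr)_{j=1}^N,\qquad U=\Bigl(\sqrt{\theta_jc/D(U_j)}\;U_j\Bigr)_{j=1}^N.
\]
They satisfy $D(Y)=a$ and $D(U)=c$. They depend continuously on $\rho$, and their $C^{0,1/2}$-norms are bounded by a constant $C$ independent of $\rho$.

For $\xi\in\C^N$ with $\abs\xi\leq C$, let $v=(Y-\xi,U)$ and $R=\max_\Sigma\abs v$. Pair $v$ with the unit vector field $((\sqrt{\theta_j}\gamma_j)_j,(\sqrt{\theta_j}\zeta_j)_j)$ and integrate against $\nu$. The constant $\xi$ does not contribute, because $\int\gamma_j\,d\nu=0$. By \eqref{eq:pairing},
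\begin{equation}\label{eq:R}
RA\geq\sum_{j=1}^N\theta_j\Bigl(\sqrt{aD(X_j)}+\sqrt{cD(U_j)}\Bigr)\geq(1-2\delta)A.
\end{equation}
Let $Z=(Y-\xi)/R$, and let $u$ be the odd function which equals $\abs U/R$ on $H$. Then $V=(Z,u)$ satisfies
\begin{equation}\label{eq:V}
\abs V=\abs v/R\leq1,\qquad D(Z)\leq(1-2\delta)^{-2}a,\qquad D(u)\leq(1-2\delta)^{-2}c.
\end{equation}

\emph{Step 2: the fixed point.}
On $\mathcal K\times\{\abs\xi\leq C\}\times[-\sqrt B,\sqrt B]$ consider the map
\[
(\rho,\xi,b)\longmapsto\biggl(\hat\rho,\ \frac{\int\chi Y\,d\mu}{\int\chi\,d\mu},\ \Bigl[\frac1M\int\chi u\,d\mu\Bigr]\biggr),
\]
where $\hat\rho$ is the nearest point projection of $-K^2\abs v$ onto $\mathcal K$ in $L^2(\partial\Sigma)$. This is a continuous self-map of a closed convex set. Its image is relatively compact, since $v$ is bounded in $C^{0,1/2}$. Schauder's theorem provides a fixed point. At this point (iii) holds. Since $\abs v$ is even, the projection has the form
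\begin{equation}\label{eq:rho}
\rho=\min\bigl\{K,\,K^2(t-\abs v)_+\bigr\}
\end{equation}
for some constant $t>0$.

\emph{Step 3: the boundary values.}
By \eqref{eq:rho}, the Neumann data of the harmonic map $v$ vanish wherever $\abs v\geq t$. The map $\psi=(1-t/\abs v)_+v$ vanishes wherever $\abs v\leq t$. Hence $D(v,\psi)=0$. Pointwise we have $\langle\nabla v,\nabla\psi\rangle\geq\abs{\nabla\psi}^2$, so $\psi$ is constant. It vanishes where $\rho>0$, and therefore $\psi\equiv0$. This means that $R\leq t$.

The set $\{\rho=K\}$ has length at most $A/K$. On the rest of $\partial\Sigma$, \eqref{eq:rho} gives $\abs v\geq t-1/K\geq R-1/K$, and so $\abs V\geq1-2/K$ by \eqref{eq:R}. Together with \eqref{eq:V}, this proves (i) and (ii) if $\delta$ is small and $K$ is large.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:pants} and \ref{thm:main}]
It suffices to prove Theorem~\ref{thm:main}. Let $\mu$ be the admissible weight of mass $M=\frac12\bar\sigma_1(\Sigma,g)$ associated with $g$, and assume that $M\geq A$. We show that $M=A$ and that $\mu$ is even. Proposition~\ref{prop:even} then provides the $\sigma$-homothety. Conversely, every surface $\sigma$-homothetic to $\Xi_n$ attains equality by Proposition~\ref{prop:model}.

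Apply Proposition~\ref{prop:test} with $\varepsilon\to0$. Along a subsequence, $b_\varepsilon\to b$, and $u_\varepsilon\to u$ weakly in $H^1(\Sigma)$ and strongly in $L^2(\partial\Sigma)$. The limit $u$ is odd, with $\abs u\leq1$ and $D(u)\leq c$. With $\chi$ as in \eqref{eq:chi}, we still have $b=[\frac1M\int\chi u\,d\mu]$. Let $E=b^2c/(1-b^2)$. We claim that
\begin{align}
0\leq I_\mu(\chi u)&\leq A+E-\int\chi^2d\mu+\frac1M\Bigl(\int\chi u\,d\mu\Bigr)^2,\label{eq:one}\\
\int\chi^2(1-u^2)\,d\mu&\leq a+E,\label{eq:two}\\
\int\chi^2d\mu&\leq2\pi+E.\label{eq:three}
\end{align}
For \eqref{eq:one}, note that $I_\mu(\chi_\varepsilon u_\varepsilon)\leq I_\mu(\chi_\varepsilon V_\varepsilon)$ by \eqref{eq:adm}. We estimate the right-hand side by Lemma~\ref{lem:chi} and Proposition~\ref{prop:test}, and use weak lower semicontinuity on the left. In the same way, \eqref{eq:two} is the limit of $I_\mu(\chi_\varepsilon Z_\varepsilon)\geq0$. No convergence of $Z_\varepsilon$ is needed here. Finally, \eqref{eq:three} follows from $I_\mu(\chi z)\geq0$ and Lemma~\ref{lem:chi}, where $z$ is Weinstock's test map for the measure $\chi\mu$.

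Towards a contradiction, suppose that $b\neq0$. Replacing $(u,b)$ with $(-u,-b)$ if necessary, we may assume that $b>0$. Set
\[
f=u\sqrt{1-b^2u^2},\qquad m=\frac1M\int f\,d\mu,\qquad h=\frac1M\int u^2d\mu\leq1.
\]
Then
\[
\int\chi^2d\mu=M(1+2bm),\qquad\int\chi u\,d\mu=M(m+bh).
\]
Since $b=[m+bh]$, we have $m\geq b(1-h)\geq0$. Moreover, $\abs{\nabla f}\leq\abs{\nabla u}$ and $c/M\leq\kappa$, so $I_\mu(f)\geq0$ yields
\[
(1-b^2)h\leq\kappa+m^2.
\]
We deduce that
\[
m\geq b(1-\kappa-b^2).
\]
This is immediate if $h\leq\kappa+b^2$. Otherwise $m^2\geq(1-b^2)(\kappa+b^2)-\kappa=b^2(1-\kappa-b^2)$, and we use $0<1-\kappa-b^2<1$. As $\Theta(b^2)\geq\Theta(B)>0$ by Lemma~\ref{lem:numbers}, it follows that
\begin{equation}\label{eq:gain}
\frac1M\Bigl(\int\chi^2d\mu-E\Bigr)\geq1+2b^2(1-\kappa-b^2)-\frac{b^2\kappa}{1-b^2}=1+b^2+b^2\Theta(b^2)>1+b^2.
\end{equation}
If $b^2<B$, then $\int\chi u\,d\mu=Mb$, and \eqref{eq:one} bounds the left-hand side of \eqref{eq:gain} by $A/M+b^2\leq1+b^2$. If $b^2=B$, then \eqref{eq:three} bounds it by $2\pi/M\leq2\pi/A\leq1+b^2$. Both cases are impossible.

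Hence $b=0$. This means that $\chi=1$, $E=0$ and $\int u\,d\mu=0$. Now \eqref{eq:one} reads $0\leq I_\mu(u)\leq A-M$, so $M=A$ and $I_\mu(u)=0$. By \eqref{eq:two}, $\int u^2d\mu\geq c>0$. Thus $u$ is an eigenfunction of $\mu$ with eigenvalue $1$. Being odd, it is also an eigenfunction of $\iota_*\mu$ with eigenvalue $1$, and so $u\mu=u\,\iota_*\mu$. Since $u$ vanishes on no boundary arc, $\mu$ is even.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:area}]
Let $\Sigma\subset\B^3$ be such a surface. It has $\sigma_1=1$ by \cite{CG}, and its boundary length is twice its area. So the inequality follows from Theorem~\ref{thm:pants}.

In the case of equality there is a conformal diffeomorphism $\Phi\colon\Xi_3\to\Sigma$ preserving boundary length. Its components are first eigenfunctions on $\Xi_3$. In genus zero the first eigenspace has dimension at most three \cite[Theorem~2.3]{FS16}, so $\Phi$ is the restriction of a linear map $L$ of $\R^3$. This map is conformal on every tangent plane of $\Xi_3$. As $\Xi_3$ is minimal and not flat, its tangent planes contain an open set of planes. Hence $L$ is a multiple of an orthogonal map. It sends $\partial\Xi_3$ into the unit sphere, so it is orthogonal.
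\end{proof}

\begin{thebibliography}{99}
\bibitem{Cal} E.~Calabi, \emph{Examples of Bernstein problems for some nonlinear equations}, Proc. Sympos. Pure Math. \textbf{15} (1970), 223--230.
\bibitem{CO} H.~Chen and B.~Osting, \emph{A spectral zoo of genus-zero free boundary minimal surfaces with many boundary components}, arXiv:2611.31936.
\bibitem{CG} O.~Chodosh and M.~Gianocca, preprint (2026); the result is quoted here from \cite[\S\,1]{CO} and \cite[\S\,1]{PZ}.
\bibitem{Dub} V.\,N.~Dubinin, \emph{On the change in harmonic measure under symmetrization}, Mat. Sb. \textbf{124} (1984), 272--279.
\bibitem{Dur} P.~Duren, \emph{Harmonic mappings in the plane}, Cambridge University Press, 2004.
\bibitem{FPZ} A.~Folha, F.~Pacard and T.~Zolotareva, \emph{Free boundary minimal surfaces in the unit 3-ball}, Manuscripta Math. \textbf{154} (2017), 359--409.
\bibitem{FrSc} G.~Franz and M.\,B.~Schulz, \emph{Topological control for min-max free boundary minimal surfaces}, arXiv:2307.00941.
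\bibitem{FS11} A.~Fraser and R.~Schoen, \emph{The first Steklov eigenvalue, conformal geometry, and minimal surfaces}, Adv. Math. \textbf{226} (2011), 4011--4030.
\bibitem{FS16} A.~Fraser and R.~Schoen, \emph{Sharp eigenvalue bounds and minimal surfaces in the ball}, Invent. Math. \textbf{203} (2016), 823--890.
\bibitem{GL} A.~Girouard and J.~Lagac\'e, \emph{Large Steklov eigenvalues via homogenisation on manifolds}, Invent. Math. \textbf{226} (2021), 1011--1056.
\bibitem{HPS} J.~Hersch, L.\,E.~Payne and M.\,M.~Schiffer, \emph{Some inequalities for Stekloff eigenvalues}, Arch. Rational Mech. Anal. \textbf{57} (1974), 99--114.
\bibitem{KKMS} M.~Karpukhin, R.~Kusner, P.~McGrath and D.~Stern, \emph{Embedded minimal surfaces in $\mathbb S^3$ and $\B^3$ via equivariant eigenvalue optimization}, arXiv:2402.13121.
\bibitem{KS} M.~Karpukhin and D.~Stern, \emph{From Steklov to Laplace: free boundary minimal surfaces with many boundary components}, Duke Math. J. \textbf{173} (2024).
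\bibitem{Ket} D.~Ketover, \emph{Free boundary minimal surfaces of unbounded genus}, arXiv:1612.08691.
\bibitem{LP} P.~Laurain and R.~Petrides, \emph{Regularity and quantification for harmonic maps with free boundary}, Adv. Calc. Var. \textbf{10} (2017), 69--82.
\bibitem{Lew} H.~Lewy, \emph{On minimal surfaces with partially free boundary}, Comm. Pure Appl. Math. \textbf{4} (1951), 1--13.
\bibitem{OKO} \'E.~Oudet, C.-Y.~Kao and B.~Osting, \emph{Computation of free boundary minimal surfaces via extremal Steklov eigenvalue problems}, ESAIM Control Optim. Calc. Var. \textbf{27} (2021), Paper No.~34.
\bibitem{PZ} D.~Parise and J.\,J.~Zhu, \emph{Uniqueness of free boundary minimal annuli}, arXiv:2609.17512.
\bibitem{Sche} C.~Scheven, \emph{Partial regularity for stationary harmonic maps at a free boundary}, Math. Z. \textbf{253} (2006), 135--157.
\bibitem{Sch} M.\,B.~Schulz, \emph{Equivariant free boundary minimal discs and annuli in ellipsoids}, arXiv:2406.13465.
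\bibitem{Wei} R.~Weinstock, \emph{Inequalities for a classical eigenvalue problem}, J. Rational Mech. Anal. \textbf{3} (1954), 745--753.
\end{thebibliography}

\end{document}
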